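\documentclass{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theoremletter}{Theorem}
\renewcommand{\thetheoremletter}{\Alph{theoremletter}}
\newtheorem{corollaryletter}[theoremletter]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definitionletter}[theoremletter]{Definition}
\newtheorem{exampleletter}[theoremletter]{Example}
\numberwithin{equation}{section}
\setlist[enumerate]{label=(\roman*),itemsep=2pt}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\cR}{\mathcal R}
\newcommand{\acts}{\curvearrowright}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\GL}{GL}
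\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\dist}{dist}

\title{Orbit equivalence rigidity for linear actions on tori\\
and classification of the associated II$_1$ factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We study orbit equivalences between the actions $\Gamma\acts\T^d$ of
subgroups $\Gamma\subseteq\GL_d(\Z)$. For strongly irreducible and proximal
groups, we prove that every stable orbit equivalence between two such actions is
an affine conjugacy, up to moving points within their orbits. This covers all
nonamenable subgroups of $\GL_2(\Z)$ and all Zariski dense subgroups of
$\SL_d(\Z)$, including the free ones. It follows that the orbit equivalence
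relation of $\SL_2(\Z)\acts\T^2$ has an outer automorphism group of order two. We
also classify the II$_1$ factors $L(\Z^2\rtimes\Gamma)$, for nonamenable
$\Gamma\subseteq\GL_2(\Z)$, up to stable isomorphism.
\end{abstract}

\section{Introduction}

Every subgroup $\Gamma\subseteq\GL_d(\Z)$ acts on the torus $\T^d=\R^d/\Z^d$. This
action is essentially free and preserves the Haar measure. We write $\cR(\Gamma)$
for its orbit equivalence relation, and
$\Out(\cR(\Gamma))=\Aut(\cR(\Gamma))/[\cR(\Gamma)]$ for the quotient of the
automorphism group by the full group. A basic problem is to decide when two of these
relations are isomorphic and to find all isomorphisms.

The answer is known in two extreme cases. For amenable $\Gamma$, all ergodic
relations $\cR(\Gamma)$ are isomorphic \cite{OW80}. For finite index subgroups of
$\SL_d(\Z)$ with $d\ge3$, Zimmer's cocycle superrigidity theorem applies
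\cite{Zim80}, and Furman used it to describe the orbit equivalences and to compute
the outer automorphism groups \cite{Fur99,Fur05}.

Cocycle superrigidity fails for $\SL_2(\Z)$ and for free subgroups of $\SL_d(\Z)$.
Nevertheless, the actions on $\T^2$ have a rigidity property of their own, namely
the relative property (T) of $\Z^2\subseteq\Z^2\rtimes\Gamma$ for nonamenable
$\Gamma\subseteq\SL_2(\Z)$ \cite{Bur91}. In \cite{Pop06}, Popa deduced from it that
$\Out(\cR(\Gamma))$ is countable. Combining it with Gaboriau's invariants
\cite{Gab00}, he also proved that $L(\Z^2\rtimes\SL_2(\Z))$ has trivial fundamental
group. The same rigidity property underlies the uncountable families of orbit
inequivalent actions of free groups in \cite{GP05}, and the actions of free groups
without outer automorphisms in \cite{PV10,Gab11}. These results rest on separability
arguments, which do not identify the isomorphisms of a given relation. As far as we
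know, it has remained open whether $\Out(\cR(\SL_2(\Z)))$ is finite, and which free
subgroups of $\SL_2(\Z)$ of the same rank have orbit equivalent actions on $\T^2$.

In this paper, we answer both questions. Our method works in every dimension, for the
following groups.

\begin{definitionletter}\label{def.groups}
Let $d\ge2$. A subgroup $\Gamma\subseteq\GL_d(\Z)$ is \emph{strongly irreducible} if
it preserves no nonempty finite union of nonzero proper subspaces of $\R^d$. It is
\emph{proximal} if it contains a proximal element, i.e.\ a matrix that has exactly
one eigenvalue of maximal modulus, counted with algebraic multiplicity.
\end{definitionletter}

Both properties hold for all nonamenable subgroups of $\GL_2(\Z)$, for their images
under the symmetric power representations, and for all Zariski dense subgroups of
$\SL_d(\Z)$ (see \cite{GM89}).

A \emph{stable orbit equivalence} between $\Gamma\acts\T^d$ and $\Lambda\acts\T^{d'}$
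is a nonsingular isomorphism $\theta:U\to U'$ between subsets of positive measure
such that $\theta(\Gamma x\cap U)=\Lambda\theta(x)\cap U'$ for a.e.\ $x\in U$. Our
main result describes all of them.

\begin{theoremletter}\label{thm.main}
Let $\Gamma\subseteq\GL_d(\Z)$ and $\Lambda\subseteq\GL_{d'}(\Z)$ be strongly
irreducible and proximal. Let $\theta:U\to U'$ be a stable orbit equivalence between
$\Gamma\acts\T^d$ and $\Lambda\acts\T^{d'}$. Then $d=d'$, and there exist a matrix
$B\in\GL_d(\Z)$ with $B\Gamma B^{-1}=\Lambda$ and a point $b\in\T^d$ fixed by
$\Lambda$ such that
\[
  \theta(x)\in\Lambda\cdot(Bx+b)\qquad\text{for a.e. }x\in U.
\]
In particular, $U$ and $U'$ have the same measure.
\end{theoremletter}

No regularity of $\theta$ and no integrability of its cocycle are assumed, and the
groups need not be finitely generated. Write $\Aff(\Gamma)$ for the group of maps
$x\mapsto Bx+b$, where $B\in\GL_d(\Z)$ normalizes $\Gamma$ and $b\in\T^d$ is fixed by
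$\Gamma$.

\begin{corollaryletter}\label{cor.out}
Let $\Gamma\subseteq\GL_d(\Z)$ be strongly irreducible and proximal. Then
$\cR(\Gamma)$ has trivial fundamental group and
$\Out(\cR(\Gamma))\cong\Aff(\Gamma)/\Gamma$. In particular,
\[
  \Out\big(\cR(\SL_2(\Z))\big)\cong\Z/2\Z
  \qquad\text{and}\qquad
  \Out\big(\cR(\GL_2(\Z))\big)=\{1\}.
\]
\end{corollaryletter}

Popa and Vaes proved in \cite{PV14} that free ergodic probability measure preserving
actions of nonamenable, weakly amenable groups in Ozawa's class $\mathcal S$ give
II$_1$ factors with a unique Cartan subalgebra. These groups include the
non-elementary hyperbolic groups and the nonamenable subgroups of $\GL_2(\Z)$.
Together with Theorem~\ref{thm.main}, this gives the following classification. We
denote by $\Gamma^{\mathsf T}$ the group of transposes of elements of $\Gamma$.

\begin{theoremletter}\label{thm.factors}
Let $\Gamma\subseteq\GL_d(\Z)$ and $\Lambda\subseteq\GL_{d'}(\Z)$ be strongly
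irreducible and proximal. Assume that $\Gamma$ is weakly amenable and belongs to
class $\mathcal S$, which is automatic when $d=2$. For $t>0$, we have
\[
  L(\Z^d\rtimes\Gamma)\cong L(\Z^{d'}\rtimes\Lambda)^t
\]
if and only if $t=1$, $d=d'$ and $\Gamma$ is conjugate to $\Lambda$ in $\GL_d(\Z)$.
Moreover,
\[
  \Out\big(L(\Z^d\rtimes\Gamma)\big)\cong
  H^1\big(\cR(\Gamma^{\mathsf T}),\T\big)\rtimes
  \big(\Aff(\Gamma^{\mathsf T})/\Gamma^{\mathsf T}\big).
\]
\end{theoremletter}

\begin{exampleletter}
For $k\ge2$, the matrices
$\left(\begin{smallmatrix}1&k\\0&1\end{smallmatrix}\right)$ and
$\left(\begin{smallmatrix}1&0\\k&1\end{smallmatrix}\right)$ generate a free group
$\Gamma_k$ of rank two. The largest integer modulo which $\Gamma_k$ is trivial is
$k$, so these groups are pairwise nonconjugate. Hence no two of the actions
$\Gamma_k\acts\T^2$ of $\mathbb F_2$ are stably orbit equivalent, and no two of the
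factors $L(\Z^2\rtimes\Gamma_k)$ are stably isomorphic.

For $n\ge2$, let $\Lambda_n\subseteq\SL_n(\Z)$ be the image of $\SL_2(\Z)$ under its
action on binary forms of degree $n-1$. The factors $L(\Z^n\rtimes\Lambda_n)$ are
solid \cite{Oza09,Jol26}. By Theorem~\ref{thm.factors}, no two of them are stably
isomorphic.
\end{exampleletter}

Our argument resembles the mechanism behind two results of Deprez in \cite{Dep19}:
the group $\R^2\rtimes\SL_2(\R)$ belongs to class $\mathcal S$, and class
$\mathcal S$ for locally compact groups is invariant under measure equivalence. These
extend theorems of Ozawa \cite{Oza09} and Sako \cite{Sak09}. In the first result, a
vector tending to infinity is replaced by its direction, which gives an equivariant
boundary that does not see bounded perturbations. In the second, asymptotically
equivariant maps are carried through an orbit equivalence, using only that its
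cocycle is bounded outside a set of small measure.

We work with vectors tending to zero. For small $v\in\R^d$, the direction
of the increment $\theta(x+v)-\theta(x)$ is an asymptotically equivariant function
of $(x,v)$. Bounded changes in the length of $v$ disappear after averaging over a
long range of scales, as in \cite[Lemma~3.2]{Dep19} and
\cite[Exercise~15.1.1]{BO08}. We obtain a boundary map and show, by the martingale
argument of Furstenberg and Guivarc'h--Raugi \cite{Fur63,GR85}, that it takes values
in points rather than measures. So at most small scales, $\theta$ approximately sends
parallel segments to parallel segments, for infinitely many directions. The main new
step is to deduce that the boundary map is projective. This is an approximate version
of the fundamental theorem of affine geometry. The measure classification of Benoist
and Quint \cite{BQ13} then shows that $\theta$ is affine.

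The comparison of a point with its small translates has appeared in this area before.
Directions of pairs of nearby points were used by Ioana \cite{Ioa10} and by Ioana and
Shalom \cite{IS13} to establish relative property (T) for equivalence relations. In
\cite{Ioa16}, Ioana used small translations to prove orbit equivalence rigidity for
translation actions with spectral gap on compact groups. There, the translations
commute with the action.

\section{Preliminaries and notation}

Tori carry their Haar probability measure. We write $\Leb$ for this measure and for
the Lebesgue measure, and $|\cdot|$ for the Euclidean norm. For a Euclidean space $V$,
we denote by $\PP(V)$ the space of lines through the origin, with the angle metric
$\angle$, and by $[a]$ the line spanned by $a\ne0$. A probability measure on $\PP(V)$
is called \emph{proper} if it gives mass zero to $\PP(W)$ for every subspace
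$W\ne V$. A \emph{projective frame} in $\R^d$ is a family of $d+1$ lines, any $d$ of
which are linearly independent.

A nonzero endomorphism $\pi$ of $V$ pushes forward every measure on $\PP(V)$ that
vanishes on $\PP(\ker\pi)$. This operation is continuous in the following sense. If
$\pi_j\to\pi\neq 0$ and if $\beta_j\to\beta$ weakly$^*$ in $\Prob(\PP(V))$, then
\begin{equation}\label{eq.push}
  \pi_j\beta_j\to\pi\beta
\end{equation}
whenever all these push-forwards are defined. Indeed, the maps induced by $\pi_j$
converge uniformly on compact subsets of $\PP(V)\setminus\PP(\ker\pi)$.

\subsection{Linear groups}

For a proximal matrix $\gamma$, we write $\gamma^+$ for the eigenline of the dominant
eigenvalue and $\gamma^<$ for the invariant complementary hyperplane. The next lemma
collects standard facts. We include the short proofs.

\begin{lemma}\label{lem.linear}
Let $\Gamma\subseteq\GL_d(\Z)$ be strongly irreducible and proximal. Put $V=\R^d$,
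and let $H$ be the Zariski identity component of the Zariski closure of $\Gamma$.
\begin{enumerate}
\item\label{linear.irr} The group $H$ acts irreducibly on $V$, and only scalar
matrices commute with $H$.
\item\label{linear.ss} The group $H$ is contained in $\SL_d$ and is semisimple
without compact factors. Some finitely generated subgroup of $\Gamma\cap H$ is
Zariski dense in $H$.
\item\label{linear.grass} For $0<k<d$, there is no $\Gamma$-invariant probability
measure on the Grassmannian $\Gr_k(V)$. In particular, $\Gamma$ is nonamenable.
\item\label{linear.erg} Let $L\subseteq V$ be a lattice. A group of affine
automorphisms of $V/L$ is ergodic whenever its linear parts contain a Zariski dense
subgroup of $H$.
\end{enumerate}
\end{lemma}

\begin{proof}
\ref{linear.irr} The subgroup $\Gamma\cap H$ has finite index, so it is irreducible
and contains a proximal element $\gamma$. A matrix commuting with $H$ preserves
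$\gamma^+$. It therefore has a real eigenspace, which must be $V$.

\ref{linear.ss} The determinant is $\pm1$ on $\Gamma$, hence $1$ on $H$. By
\ref{linear.irr}, the group $H$ is reductive with finite center. Let $K$ be the
product of the compact simple factors of the connected Lie group $H(\R)^0$. A power
of $\gamma$ can be written as $kh$, where $k\in K$ and $h$ commutes with $K$. The sum
of the generalized eigenspaces of $h$ of maximal modulus is $K$-invariant and equals
$\gamma^+$. So $K$ fixes a nonzero vector. The space of $K$-fixed vectors is
$H$-invariant, so $K$ is trivial. The last assertion follows from
\cite[Theorem~3]{Tit72}.

\ref{linear.grass} Suppose that such a measure exists. By Poincar\'e recurrence,
there is a $W\in\Gr_k(V)$ that is recurrent under each of the countably many matrices
$g\gamma g^{-1}$, $g\in\Gamma$. For each $g$, recurrence forces $W\subseteq g\gamma^<$
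or $g\gamma^+\subseteq W$. Both conditions on $g$ are Zariski closed and $H$ is an
irreducible variety, so one of them holds for all $g\in H$. By \ref{linear.irr}, the
first gives $W=0$ and the second gives $W=V$.

\ref{linear.erg} By \ref{linear.irr}, every nontrivial character of $V/L$ has an
infinite orbit under the linear parts. The moduli of the Fourier coefficients of an
invariant function in $L^2(V/L)$ are constant on these orbits, hence zero.
\end{proof}

We need two results on random walks. The first is due to Furstenberg and
Guivarc'h--Raugi, see \cite[Lemma~4.6 and Proposition~4.7]{BQ16}. It requires no
moment condition.

\begin{theorem}\label{thm.furstenberg}
Let $\Gamma\subseteq\GL_d(\Z)$ be strongly irreducible and proximal, and let
$\mu\in\Prob(\Gamma)$ have full support. Equip $\Omega=\Gamma^\N$ with the measure
$\mu^{\otimes\N}$ and the shift $\sigma$. There is a proper measure
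$\nu\in\Prob(\PP(\R^d))$ with $\nu=\sum_g\mu(g)\,g\nu$, and a Borel map
$\xi:\Omega\to\PP(\R^d)$ with distribution $\nu$, such that
$\xi(\omega)=g_1\xi(\sigma\omega)$ for a.e.\ $\omega=(g_1,g_2,\dots)$.
\end{theorem}

Since $\mu$ has full support, $\nu$ is quasi-invariant under $\Gamma$. The second
result is the special case of \cite[Theorem~1.1]{BQ13} that concerns invariant
measures.

\begin{theorem}[Benoist--Quint]\label{thm.BQ}
Let $G$ be a real Lie group, $\Delta\subseteq G$ a lattice and $\Gamma_1\subseteq G$
a finitely generated discrete subgroup. Assume that the Zariski closure of
$\Ad(\Gamma_1)$ is Zariski connected and semisimple without compact factors. Then
every ergodic $\Gamma_1$-invariant probability measure $\beta$ on $G/\Delta$ is
carried by a single orbit of the closed subgroup $\{g\in G\mid g\beta=\beta\}$.
\end{theorem}

\subsection{Increments of a stable orbit equivalence}

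From now until the end of Section~\ref{sec.affine}, we fix $\Gamma$, $\Lambda$ and
$\theta:U\to U'$ as in Theorem~\ref{thm.main}. We write $V=\R^d$, $V'=\R^{d'}$,
$X=\T^d$ and $X'=\T^{d'}$. We also fix $\mu$, $\nu$ and $\xi$ for $\Gamma$ as in
Theorem~\ref{thm.furstenberg}.

Both actions are ergodic by Lemma~\ref{lem.linear}. So we can choose, in a Borel way,
elements $\gamma_x\in\Gamma$ with $\gamma_xx\in U$ for a.e.\ $x\in X$, taking
$\gamma_x=1$ on $U$. We extend $\theta$ to a Borel map $X\to X'$ by
$\theta(x)=\theta(\gamma_xx)$. For all $x,x'$ in a conull invariant set, we have
\begin{equation}\label{eq.reduction}
  x'\in\Gamma x\iff\theta(x')\in\Lambda\theta(x).
\end{equation}
By essential freeness, the formula $\theta(\gamma x)=c(\gamma,x)\theta(x)$ defines a
cocycle $c:\Gamma\times X\to\Lambda$.

For $x\in X$ and $v\in V$, let
\[
  w(x,v)\in[-\tfrac12,\tfrac12)^{d'}
  \quad\text{be the representative of}\quad \theta(x+v)-\theta(x)\in X'.
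\]
By Lusin's theorem, every Borel map $f$ from $X$ to a separable metric space is
\emph{continuous in measure}: $\dist(f(\,\cdot+v),f(\cdot))\to0$ in measure when
$v\to0$.

\begin{lemma}\label{lem.increments}
The increments have the following properties.
\begin{enumerate}
\item\label{inc.small} We have $w(\cdot,v)\to0$ in measure when $v\to0$.
\item\label{inc.nonzero} For every $v\in V\setminus\Z^d$, we have $w(x,v)\ne0$ for
a.e.\ $x$.
\item\label{inc.equiv} For every $\gamma\in\Gamma$, the measure of the set
$\{x\mid w(\gamma x,\gamma v)\ne c(\gamma,x)w(x,v)\}$ tends to zero when $v\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Point \ref{inc.small} is the continuity in measure of $\theta$. If $w(x,v)=0$, then
outside a null set \eqref{eq.reduction} gives $(\gamma-1)x=v$ in $X$ for some
$\gamma\ne1$. Each of these equations defines a null set, which proves
\ref{inc.nonzero}.

For \ref{inc.equiv}, the map $c(\gamma,\cdot)$ takes values in a discrete set. So
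$c(\gamma,x+v)=c(\gamma,x)$ outside a set whose measure tends to zero. For such $x$,
the vectors $w(\gamma x,\gamma v)$ and $c(\gamma,x)w(x,v)$ agree modulo $\Z^{d'}$.
Both tend to zero in measure, so they are equal with probability tending to one.
\end{proof}

\section{Stable orbit equivalences induce boundary maps}\label{sec.boundary}

In this section, we show that the direction of a small increment of $\theta$ is
determined by the base point and the direction of the displacement. Let $P_n$ be the
distribution of the pair $(x,t)\in X\times(0,\infty)$, where $x$ is uniform in $X$,
$t=e^{-\tau}$, and $\tau$ is uniform in $[n,2n]$ and independent of $x$. For $y\in V$,
put
\[
  F(y)=w(x,ty).
\]
We regard $F(y)$ as a random variable depending on $(x,t)$. Note that $F(0)=0$.

\begin{proposition}\label{prop.boundary}
There exist a Borel map $\varphi:X\times\PP(V)\to\PP(V')$ and an infinite set
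$I\subseteq\N$ with the following properties.
\begin{enumerate}
\item\label{bd.equiv} For all $\gamma\in\Gamma$, we have
$\varphi(\gamma x,\gamma u)=c(\gamma,x)\varphi(x,u)$ for
$\Leb\otimes\nu$-a.e.\ $(x,u)$.
\item\label{bd.proper} For a.e.\ $x$, the image of $\nu$ under $\varphi(x,\cdot)$ is
proper.
\item\label{bd.direction} For $\nu$-a.e.\ line $u$, the following holds. For all
$y\in V$ and all nonzero $v\in u$, the vector $F(y+v)-F(y)$ is nonzero with
$P_n$-probability tending to one, and
\[
  \angle\big([F(y+v)-F(y)],\varphi(x,u)\big)\to0
\]
in $P_n$-probability when $n\to\infty$ in $I$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $u\in\PP(V)$, let $\pm\hat u$ be its two unit vectors. By
Lemma~\ref{lem.increments}\ref{inc.nonzero}, the formula
\[
  \eta_n(x,u)=\frac1{2n}\sum_{\pm}\int_n^{2n}
  \delta_{[w(x,\pm e^{-\tau}\hat u)]}\,d\tau
\]
defines $\eta_n(x,u)\in\Prob(\PP(V'))$ for a.e.\ $(x,u)$.

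Fix $\gamma\in\Gamma$. In the formula for $\eta_n(\gamma x,\gamma u)$, the
displacements are the vectors $\gamma(\pm e^{-\tau}\hat u)$, with $\tau$ ranging over
the interval $[n,2n]+\log|\gamma\hat u|$. This shift is bounded independently of $u$
and $n$. Together with Lemma~\ref{lem.increments}\ref{inc.equiv}, this gives
\begin{equation}\label{eq.asymptotic}
  \lim_{n\to\infty}\ \sup_{u}\int_X
  \big\|\eta_n(\gamma x,\gamma u)-c(\gamma,x)\eta_n(x,u)\big\|\,dx=0,
\end{equation}
where the norm is total variation.

View the $\eta_n$ as elements of the unit ball of the dual of the separable Banach
space
\[
  L^1\big(X\times\PP(V),\Leb\otimes\nu;\,C(\PP(V'))\big).
\]
Along a subsequence, they converge weakly$^*$ to a Borel map
$\eta:X\times\PP(V)\to\Prob(\PP(V'))$. Since $\nu$ is quasi-invariant, the operation
that sends $\eta$ to the map $(x,u)\mapsto c(\gamma,x)^{-1}\eta(\gamma x,\gamma u)$
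is weakly$^*$ continuous. So \eqref{eq.asymptotic} implies that
\begin{equation}\label{eq.equivariant}
  \eta(\gamma x,\gamma u)=c(\gamma,x)\eta(x,u)
  \qquad\text{for all $\gamma\in\Gamma$ and a.e. }(x,u).
\end{equation}
By Lemma~\ref{lem.dirac} below, $\eta(x,u)=\delta_{\varphi(x,u)}$ for a Borel map
$\varphi$ satisfying \ref{bd.equiv} and \ref{bd.proper}.

We test the weak$^*$ convergence against the function
$(x,u)\mapsto\angle(\cdot,\varphi(x,u))$. After passing to a further subsequence $I$,
we find for $\nu$-a.e.\ $u$ and both signs that
\begin{equation}\label{eq.unit}
  \angle\big([w(x,\pm t\hat u)],\varphi(x,u)\big)\to0
  \qquad\text{in $P_n$-probability}.
\end{equation}
Fix such a $u$, a vector $y\in V$ and a nonzero $v\in u$. The vectors $F(y+v)-F(y)$
and $w(x+ty,tv)$ agree modulo $\Z^{d'}$ and tend to zero in probability. So they are
equal and nonzero with probability tending to one. The substitution
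$(x,t)\mapsto(x+ty,|v|t)$ changes $P_n$ by at most $2|\log|v||/n$ in total variation.
Hence \eqref{eq.unit} gives
\[
  \angle\big([w(x+ty,tv)],\varphi(x+ty,u)\big)\to0
\]
in probability. Finally, $\varphi(\cdot,u)$ is continuous in measure and
$t\le e^{-n}$, so we may replace $\varphi(x+ty,u)$ by $\varphi(x,u)$.
\end{proof}

The lemma used above adapts the proof of Theorem~\ref{thm.furstenberg} to the cocycle
$c$.

\begin{lemma}\label{lem.dirac}
Let $\eta:X\times\PP(V)\to\Prob(\PP(V'))$ be a Borel map satisfying
\eqref{eq.equivariant}. Then $\nu_x=\int\eta(x,u)\,d\nu(u)$ is proper for a.e.\ $x$,
and $\eta(x,u)$ is a Dirac measure for a.e.\ $(x,u)$.
\end{lemma}

\begin{proof}
For $g\in\Gamma$, put
\[
  \nu_x^g=c(g,g^{-1}x)\,\nu_{g^{-1}x}=\int\eta(x,gu)\,d\nu(u).
\]
The stationarity of $\nu$ gives
\begin{equation}\label{eq.stationary}
  \nu_x=\sum_{g\in\Gamma}\mu(g)\,\nu_x^g .
\end{equation}

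\paragraph{Step 1. The measures $\nu_x$ are proper.}
Suppose not. Let $k<d'$ be minimal such that $\nu_x$ charges $\PP(W)$ for some
$W\in\Gr_k(V')$, for a nonnull set of $x$. Let $f(x)$ be the supremum of
$\nu_x(\PP(W))$ over $W\in\Gr_k(V')$. By minimality of $k$, for a.e.\ $x$, distinct
$k$-dimensional subspaces have a $\nu_x$-null intersection. So when $f(x)>0$, the
supremum is attained on a finite nonempty set $\mathcal W_x$.

By \eqref{eq.stationary}, we have $f(x)\le\sum_g\mu(g)f(g^{-1}x)$. Both sides have the
same integral, so they are equal a.e. By strict convexity of $L^2(X)$, the function
$f$ is invariant, hence equal to a positive constant. The equality also shows that
$c(g,g^{-1}x)^{-1}\mathcal W_x\subseteq\mathcal W_{g^{-1}x}$ for all $g$. Therefore
$\mathcal W_{gx}=c(g,x)\mathcal W_x$.

Since $\theta:U\to U'$ is a stable orbit equivalence, the formula
$\mathcal W'_{\lambda\theta(x)}=\lambda\mathcal W_x$, for $x\in U$ and
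$\lambda\in\Lambda$, defines a $\Lambda$-equivariant family of finite subsets of
$\Gr_k(V')$ over a conull subset of $X'$. Integrating the uniform probability
measures on these sets, we get a $\Lambda$-invariant probability measure on
$\Gr_k(V')$. This contradicts Lemma~\ref{lem.linear}\ref{linear.grass}.

\paragraph{Step 2. For a.e.\ $x\in U$ and every proximal $\lambda\in\Lambda$, the
measure $\delta_{\lambda^+}$ lies in the closure of $\{\nu_x^g\mid g\in\Gamma\}$.}
By Lusin's theorem, $U$ is, up to a null set, a countable union of compact sets $K_0$
on which $x\mapsto\nu_x$ is continuous and takes proper values. Fix $K_0$ and
$\lambda$. By Poincar\'e recurrence in $X'$, for a.e.\ $x\in K_0$ there are integers
$n_j\to\infty$ and points $z_j\in K_0$ with $\lambda^{-n_j}\theta(x)=\theta(z_j)$.
Write $x=g_jz_j$ with $g_j\in\Gamma$. Then $c(g_j,z_j)=\lambda^{n_j}$, so that
$\nu_x^{g_j}=\lambda^{n_j}\nu_{z_j}$. Along a subsequence, $z_j$ converges in $K_0$
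and $\lambda^{n_j}/\|\lambda^{n_j}\|$ converges to an endomorphism with image
$\lambda^+$. By \eqref{eq.push}, we get $\nu_x^{g_j}\to\delta_{\lambda^+}$.

\paragraph{Step 3. The measures $\eta(x,u)$ are Dirac measures.}
For $\omega=(g_1,g_2,\dots)\in\Omega$, put
\[
  b_n=g_1\cdots g_n,\qquad x_n=b_n^{-1}x,\qquad h_n=c(b_n,x_n).
\]
The cocycle identity gives $\nu_x^{b_ng}=h_n\nu_{x_n}^g$. Since
$\xi(\omega)=b_n\xi(\sigma^n\omega)$, the measure $\nu_x^{b_n}$ is the conditional
expectation of $\eta(x,\xi(\omega))$ given $x,g_1,\dots,g_n$. So it converges almost
surely to $\eta(x,\xi(\omega))$. For $f\in C(\PP(V'))$, the orthogonality of
martingale increments gives
\[
  \sum_{n}\sum_{g\in\Gamma}\mu(g)\,
  \mathbb E\,\big|\nu_x^{b_ng}(f)-\nu_x^{b_n}(f)\big|^2\le\|f\|_\infty^2 .
\]
As $\mu$ has full support, we conclude that for a.e.\ $(x,\omega)$,
\begin{equation}\label{eq.limit}
  h_n\nu_{x_n}^g\to\eta(x,\xi(\omega))\qquad\text{for all }g\in\Gamma.
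\end{equation}

Take a compact set $K\subseteq U$ on which all maps $x\mapsto\nu_x^g$ are continuous
and take proper values, and such that the conclusion of Step~2 holds at every point
of $K$. By Lusin's theorem, countably many such sets cover $U$ up to a null set. The
map $(x,\omega)\mapsto(g_1^{-1}x,\sigma\omega)$ preserves the measure. So for a.e.\
$(x,\omega)\in K\times\Omega$, we have $x_n\in K$ for infinitely many $n$.

Fix such a pair for which \eqref{eq.limit} holds. Choose a subsequence along which
$x_n\in K$ converges to a point $z\in K$ and $h_n/\|h_n\|$ converges to an
endomorphism $\pi\ne0$. By \eqref{eq.push} and \eqref{eq.limit},
\[
  \pi\nu_z^g=\eta(x,\xi(\omega))\qquad\text{for all }g\in\Gamma.
\]
The lines $\lambda^+$, for proximal $\lambda\in\Lambda$, form a $\Lambda$-invariant
set and hence span $V'$. Choose $\lambda$ with $\lambda^+\not\subseteq\ker\pi$.
Applying Step~2 at $z$, and using \eqref{eq.push} once more, we obtain
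$\eta(x,\xi(\omega))=\delta_{\pi\lambda^+}$. Thus $\eta(x,u)$ is a Dirac measure for
a.e.\ $(x,u)\in U\times\PP(V)$. By \eqref{eq.equivariant}, the same holds on
$X\times\PP(V)$.
\end{proof}

\section{The boundary map is projective}\label{sec.projective}

The goal of this section is the following result.

\begin{proposition}\label{prop.projective}
We have $d=d'$. Moreover, there is a Borel map $A:X\to\GL_d(\R)$ with $|\det A(x)|=1$
such that
\begin{equation}\label{eq.cohomologous}
  c(\gamma,x)=\pm A(\gamma x)\,\gamma\,A(x)^{-1}
  \qquad\text{for all $\gamma\in\Gamma$ and a.e. }x\in X .
\end{equation}
\end{proposition}

If $d>d'$, we can exchange the two actions and obtain a contradiction from the other
case. So we assume throughout this section that $d\le d'$. We fix $\varphi$ and $I$ as
in Proposition~\ref{prop.boundary}. All limits are taken along $I$, and an event
holds \emph{with high probability} if its $P_n$-probability tends to one.

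A priori, we know nothing about the size of the increments of $\theta$. We therefore
measure all errors relative to the increments themselves. For random variables $a$
and $b$ depending on $(x,t)$, with $b\ge0$, we write
\begin{align*}
  a=o(b)&\quad\text{if}\quad \lim_n P_n(|a|\le\eps b)=1\ \text{ for all }\eps>0,\\
  a=O(b)&\quad\text{if}\quad \lim_{C\to\infty}\liminf_n P_n(|a|\le Cb)=1 .
\end{align*}
The usual rules for these symbols apply. In particular, $b=O(b')+o(b)$ implies
$b=O(b')$, and every Borel function of $x$ alone is $O(1)$.

Let $\ell=\ell(x)$ be a line in $V'$ depending in a Borel way on $x$. We say that a
random vector $a$ is \emph{aligned} with $\ell$ if $\dist(a,\ell)=o(|a|)$. If
$a_1,\dots,a_k$ are aligned with lines that are linearly independent for a.e.\ $x$,
then
\begin{equation}\label{eq.transversal}
  |a_1|+\dots+|a_k|=O(|a_1+\dots+a_k|).
\end{equation}
Indeed, this holds with a constant depending only on $x$ for the orthogonal
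projections of the $a_i$ onto the lines, and the remaining terms are
$o(|a_1|+\dots+|a_k|)$.

Call $u\in\PP(V)$ \emph{good} if it satisfies
Proposition~\ref{prop.boundary}\ref{bd.direction}. The measure $\nu$ is proper, and so
is its image under $\varphi(x,\cdot)$ for a.e.\ $x$. By Fubini's theorem, we can fix a
projective frame $u_0,\dots,u_d$ of good lines such that, for a.e.\ $x$, any
$\min(d+1,d')$ of the lines
\[
  \ell_i=\varphi(x,u_i),\qquad i=0,\dots,d,
\]
are linearly independent. We choose nonzero vectors $e_i\in u_i$ with
$e_0+\dots+e_d=0$. For all $y\in V$ and $v\in u_i$, the increment $F(y+v)-F(y)$ is
aligned with $\ell_i$.

Before proving Proposition~\ref{prop.projective}, we show in two lemmas that $F$ is
approximately linear.

\begin{lemma}\label{lem.additive}
For all $y\in V$, $i\in\{0,\dots,d\}$ and $v\in u_i$, we have
\[
  F(y+v)=F(y)+F(v)+o\big(|F(y)|+|F(v)|\big).
\]
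\end{lemma}

\begin{proof}
We first consider a parallelogram. Take $p\in V$ and $v'\in u_j$ with $j\ne i$, and
put
\begin{align*}
  a&=F(p+v)-F(p), & a'&=F(p+v'+v)-F(p+v'),\\
  b&=F(p+v')-F(p), & b'&=F(p+v+v')-F(p+v).
\end{align*}
Then $a'-a=b'-b$. Call this vector $z$, and put $S=|a|+|a'|+|b|+|b'|$. The vectors
$a,a'$ are aligned with $\ell_i$ and $b,b'$ are aligned with $\ell_j$. So $z$ lies at
distance $o(S)$ from both lines. These lines are distinct, and hence $z=o(S)$. Since
$S\le2(|a|+|b|+|z|)$, we get
\begin{equation}\label{eq.parallelogram}
  a'-a=o(|a|+|b|).
\end{equation}

Now write $y=y_1+\dots+y_d$, with one summand on each of the lines $u_j$, $j\ne i$.
Put $p_0=0$ and $p_k=y_1+\dots+y_k$, and define
\[
  a_k=F(p_k+v)-F(p_k)\qquad\text{and}\qquad b_k=F(p_k)-F(p_{k-1}).
\]
The vectors $b_1,\dots,b_d$ add up to $F(y)$. They are aligned with the lines
$\ell_j$, $j\ne i$, which are linearly independent because $d\le d'$. So
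$b_k=O(|F(y)|)$ by \eqref{eq.transversal}. By \eqref{eq.parallelogram}, we have
$a_k-a_{k-1}=o(|a_{k-1}|+|b_k|)$. Induction on $k$ gives
$a_d-a_0=o(|a_0|+|F(y)|)$. Since $a_0=F(v)$ and $a_d=F(y+v)-F(y)$, this is the
required estimate.
\end{proof}

The next lemma is a version of the fact that a measurable additive function on $\R$
is linear.

\begin{lemma}\label{lem.homogeneous}
For all $i\in\{0,\dots,d\}$ and $s\in\R$, we have $F(se_i)=sF(e_i)+o(|F(e_i)|)$.
\end{lemma}

\begin{proof}
Put $f(s)=F(se_i)$, which is a bounded Borel function of $(x,t,s)$. By
Lemma~\ref{lem.additive}, for fixed $s,s'\in\R$,
\begin{equation}\label{eq.cauchy}
  f(s+s')=f(s)+f(s')+o\big(|f(s)|+|f(s')|\big).
\end{equation}
It follows that $f(Ns)=Nf(s)+o(|f(s)|)$ for every fixed $N\in\Z$. In particular, it
suffices to treat $s\ge0$. We introduce the random variable
\[
  R=\min\Big\{\rho\ge0\ \Big|\ \Leb\{s\in[0,2]\mid|f(s)|>\rho\}\le\tfrac14\Big\}.
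\]

We claim that for every fixed $s'\in[0,1]$,
\begin{equation}\label{eq.bounded}
  |f(s')|\le5R\qquad\text{with high probability}.
\end{equation}
By \eqref{eq.cauchy}, dominated convergence and Fubini's theorem, with high
probability the inequality
\[
  |f(s+s')-f(s)-f(s')|\le\tfrac12\big(|f(s)|+|f(s')|\big)
\]
holds for a set of $s\in[0,1]$ of measure greater than $1/2$. On the other hand, the
set of $s\in[0,1]$ with $|f(s)|\le R$ and $|f(s+s')|\le R$ always has measure at
least $1/2$. Taking $s$ in both sets, we get $|f(s')|\le2R+\frac12(R+|f(s')|)$. This
proves \eqref{eq.bounded}.

Fix $s\ge0$ and an integer $N\ge1$. Write $Ns=M+s'$, where $M$ is an integer and
$s'\in[0,1)$. By \eqref{eq.cauchy} and \eqref{eq.bounded},
\[
  Nf(s)+o(|f(s)|)=Mf(1)+f(s')+o(R).
\]
This gives $f(s)=O(R)$, and then
\[
  N\big(f(s)-sf(1)\big)=f(s')-s'f(1)+o(R).
\]
By \eqref{eq.bounded}, we conclude that $|f(s)-sf(1)|\le11R/N$ with high probability.
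Since $N$ was arbitrary,
\begin{equation}\label{eq.linearR}
  f(s)=sf(1)+o(R).
\end{equation}

It remains to compare $R$ with $|f(1)|$. By \eqref{eq.linearR} and Fubini's theorem,
with high probability we have $|f(s)|\le2|f(1)|+R/2$ for all $s\in[0,2]$ outside a set
of measure at most $1/4$. By the definition of $R$, this implies $R\le2|f(1)|+R/2$. So
$R=O(|f(1)|)$, and the lemma follows from \eqref{eq.linearR}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop.projective}]
Put $a_i=F(e_i)$ and $S=|a_0|+\dots+|a_d|$. Then $a_i$ is aligned with $\ell_i$, and
$S>0$ with high probability. By Lemmas~\ref{lem.additive} and~\ref{lem.homogeneous},
for all fixed $s_0,\dots,s_d\in\R$,
\begin{equation}\label{eq.linear}
  F(s_0e_0+\dots+s_de_d)=s_0a_0+\dots+s_da_d+o(S).
\end{equation}
Taking all $s_i=1$, we get $a_0+\dots+a_d=o(S)$. If $d'>d$, then
$\ell_0,\dots,\ell_d$ are linearly independent, and \eqref{eq.transversal} gives
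$S=o(S)$. This is impossible, so $d=d'$.

Now $\ell_0,\dots,\ell_d$ is a projective frame for a.e.\ $x$. Choose a Borel map
$A:X\to\GL_d(\R)$ with $|\det A(x)|=1$ and $A(x)e_i\in\ell_i$ for all $i$. Let
$r_iA(x)e_i$ be the orthogonal projection of $a_i$ onto $\ell_i$. Then
$a_i=r_iA(x)e_i+o(S)$, and hence
\[
  \sum_{i=1}^d(r_i-r_0)e_i=\sum_{i=0}^dr_ie_i=o(S).
\]
So $r_i-r_0=o(S)$ for all $i$. It follows that $S=O(|r_0|)$, and in particular
$r_0\neq0$ with high probability. Now \eqref{eq.linear} becomes
\[
  F(y)=r_0A(x)y+o(|r_0|)\qquad\text{for every fixed }y\in V.
\]
Let $u$ be any good line and take a nonzero $y\in u$. Then $[F(y)]$ converges in
probability to both $A(x)u$ and $\varphi(x,u)$. Hence $\varphi(x,u)=A(x)u$ for a.e.\
$(x,u)$.

By Proposition~\ref{prop.boundary}\ref{bd.equiv}, for a.e.\ $x$ the matrices
$A(\gamma x)\gamma$ and $c(\gamma,x)A(x)$ act in the same way on $\nu$-a.e.\ line.
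Since $\nu$ is proper, they agree on a projective frame and are therefore
proportional. Both have determinant $\pm1$, which gives \eqref{eq.cohomologous}.
\end{proof}

\section{Stable orbit equivalences are affine}\label{sec.affine}

In this section, we prove Theorem~\ref{thm.main} and Corollary~\ref{cor.out}. We first
use \eqref{eq.cohomologous} to show that $\theta$ is affine on a set of positive
measure.

\begin{proposition}\label{prop.local}
There exist a Borel set $E\subseteq\R^d$ of positive measure and an invertible affine
map $T:\R^d\to\R^d$ such that $\theta(z+\Z^d)=T(z)+\Z^d$ for all $z\in E$.
\end{proposition}

\begin{proof}
Put $G_0=\R^d\rtimes\SL_d(\R)$ and $Y=G_0/(\Z^d\rtimes\SL_d(\Z))$. We identify $Y$
with the space of all translates of lattices of covolume one in $\R^d$. Points of
$\T^d$ are cosets of $\Z^d$, so $X$ is a closed subset of $Y$. Take $A$ as in
Proposition~\ref{prop.projective} and define
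\[
  \Phi:X\to Y:\quad \Phi(x)=A(x)^{-1}\theta(x).
\]
By \eqref{eq.cohomologous}, we have $\Phi(\gamma x)=\pm\gamma\Phi(x)$. So the
probability measure
\[
  \beta=\frac12\int_X\big(\delta_{(x,\Phi(x))}+\delta_{(x,-\Phi(x))}\big)\,dx
\]
on $Y\times Y$ is invariant under the diagonal action of $\Gamma$.

Let $H$ be as in Lemma~\ref{lem.linear}, and take a finitely generated subgroup
$\Gamma_1\subseteq\Gamma\cap H$ that is Zariski dense in $H$. Since $\Gamma_1$ is
ergodic on $X$, every $\Gamma_1$-invariant set of positive $\beta$-measure has
measure at least $1/2$. So there is an ergodic $\Gamma_1$-invariant probability
measure $\beta_1\le2\beta$. Its first marginal is the Haar measure of $X$, and its
conditional measures over $X$ have at most two points in their support.

We apply Theorem~\ref{thm.BQ} to the diagonal copy of $\Gamma_1$ in $G_0\times G_0$.
Its hypothesis holds by Lemma~\ref{lem.linear}\ref{linear.ss}. Let $J$ be the
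identity component of the stabilizer of $\beta_1$. Then $J$ is normalized by
$\Gamma_1$, and some $J$-orbit $\mathcal O$ has positive $\beta_1$-measure. We now
determine $J$.

The first coordinate of an element of $J$ preserves $X\subseteq Y$, so its linear part
preserves $\Z^d$. Since $J$ is connected, this linear part is trivial. So projection
to the first coordinate is a homomorphism $p:J\to\R^d$. It is onto, because otherwise
$\mathcal O$ would project to a null subset of $X$. The identity component of
$\ker p$ preserves almost every conditional measure of $\beta_1$, and hence fixes a
point of $Y$. Point stabilizers in $G_0$ are discrete, so $\ker p$ is discrete.
Consequently, the Lie algebra of $J$ is abelian and has the form
\[
  \big\{\big(v,(Cv,D(v))\big)\ \big|\ v\in\R^d\big\}
  \subseteq\R^d\times\big(\R^d\rtimes\mathfrak{sl}_d(\R)\big),
\]
for linear maps $C:\R^d\to\R^d$ and $D:\R^d\to\mathfrak{sl}_d(\R)$. For
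$\gamma\in\Gamma_1$, we have $C\gamma=\gamma C$ and
$D(\gamma v)=\gamma D(v)\gamma^{-1}$. By Lemma~\ref{lem.linear}\ref{linear.irr}, the
map $C$ is a scalar $\rho\in\R$.

We claim that $D=0$. The matrices $D(v)$ commute, so they generate a commutative
unital algebra $\mathfrak a$ that is normalized by $\Gamma_1$. The common kernel of
the nilpotent elements of $\mathfrak a$ is nonzero and $\Gamma_1$-invariant, hence
equal to $\R^d$. So $\mathfrak a$ is a finite product of copies of $\R$ and
$\mathbb C$, and its automorphism group is finite. A finite index subgroup of
$\Gamma_1$ therefore commutes with $\mathfrak a$, and so does $H$. By
Lemma~\ref{lem.linear}\ref{linear.irr}, every $D(v)$ is scalar. Since its trace is
zero, the claim follows.

We conclude that $\mathcal O=\{(z+\Z^d,\Phi_0+\rho z)\mid z\in\R^d\}$ for some
$\Phi_0\in Y$. Since $\beta(\mathcal O)>0$, there is a set of $z\in\R^d$ of positive
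measure for which
\[
  \theta(z+\Z^d)=\pm A(z+\Z^d)(\Phi_0+\rho z).
\]
For these $z$, the matrix $A(z+\Z^d)$ maps the lattice underlying $\Phi_0$ onto
$\Z^d$. There are only countably many such matrices. So the matrix and the sign are
constant on a subset $E$ of positive measure. On $E$, the map $\theta$ is given by an
affine map $T$ whose linear part is $\rho$ times an invertible matrix. Finally,
$\rho\ne0$, because $\theta$ is countable-to-one on a conull set by
\eqref{eq.reduction}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.main}]
We know that $d=d'$. Take $E$ and $T$ as in Proposition~\ref{prop.local}, and let
$\widetilde\Gamma=\Z^d\rtimes\Gamma$ and $\widetilde\Lambda=\Z^d\rtimes\Lambda$ act on
$\R^d$ by affine maps. After removing a null set from $E$, it follows from
\eqref{eq.reduction} that
\begin{equation}\label{eq.local}
  z'\in\widetilde\Gamma z\iff T(z')\in\widetilde\Lambda\,T(z)
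  \qquad\text{for all }z,z'\in E .
\end{equation}
Put $\Sigma=\widetilde\Gamma\cap T^{-1}\widetilde\Lambda T$. We prove that
$\Sigma=\widetilde\Gamma$.

Suppose that $g\in\widetilde\Gamma$ and that $E\cap g^{-1}E$ has positive measure. By
\eqref{eq.local}, there is an $h\in\widetilde\Lambda$ such that the affine maps $Tg$
and $hT$ agree on a set of positive measure. They are then equal, so $g\in\Sigma$.
Put $E_1=\Sigma E$. It follows that the sets $gE_1$, for
$g\in\widetilde\Gamma/\Sigma$, are essentially disjoint. By ergodicity of
$\Gamma\acts X$, they cover $\R^d$ up to a null set.

Let $\Gamma_0\subseteq\Gamma$ be the group of linear parts of elements of $\Sigma$.
The above partition defines a $\Gamma$-equivariant map $X\to\Gamma/\Gamma_0$. Its
fibers have equal measure, so $\Gamma_0$ has finite index. By
Lemma~\ref{lem.linear}\ref{linear.erg}, the group $\Gamma_0$ is ergodic on $X$, which
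forces $\Gamma_0=\Gamma$. Put $L=\Sigma\cap\Z^d$. Then the sets $E_1+m$, for
$m\in\Z^d/L$, partition $\R^d$ up to a null set. The subgroup $L$ is
$\Gamma$-invariant, so it is either trivial or of finite index in $\Z^d$.

If $L$ is trivial, then $\Leb(E_1)=1$. The image of the Lebesgue measure on
$E_1\times E_1$ under the map $(z,z')\mapsto[z-z']$ is then a $\Gamma$-invariant
probability measure on $\PP(\R^d)$. This contradicts
Lemma~\ref{lem.linear}\ref{linear.grass}. So $L$ has finite index. The set $E_1/L$ is
a $\Sigma$-invariant subset of the torus $\R^d/L$, and it is conull by
Lemma~\ref{lem.linear}\ref{linear.erg}. Hence $L=\Z^d$ and $\Sigma=\widetilde\Gamma$.

This shows that $T\widetilde\Gamma T^{-1}\subseteq\widetilde\Lambda$. Condition
\eqref{eq.local} is symmetric, so the same argument for $T^{-1}$ and $T(E)$ gives
$T\widetilde\Gamma T^{-1}=\widetilde\Lambda$. Write $T(z)=Bz+b$. Comparing
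translations and linear parts, we find that $B\Z^d=\Z^d$, that $B\Gamma B^{-1}=\Lambda$
and that $b-\lambda b\in\Z^d$ for all $\lambda\in\Lambda$. So $T$ induces an affine
automorphism of $\T^d$ that conjugates $\Gamma$ onto $\Lambda$.

The set $\{x\mid\theta(x)\in\Lambda T(x)\}$ is $\Gamma$-invariant and contains the
image of $E$. So it is conull. Finally, the injective map $T^{-1}\circ\theta$ on $U$
moves every point within its $\Gamma$-orbit, and therefore preserves the measure.
This gives $\Leb(U)=\Leb(U')$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor.out}]
Apply Theorem~\ref{thm.main} with $\Lambda=\Gamma$. The equality $\Leb(U)=\Leb(U')$
means that the fundamental group is trivial. Taking $U=U'=\T^d$, we see that the
natural homomorphism $\Aff(\Gamma)\to\Out(\cR(\Gamma))$ is onto. An element of its
kernel agrees with some $\gamma\in\Gamma$ on a set of positive measure, and hence
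equals $\gamma$. For the last assertion, note that $\SL_2(\Z)$ is normal in
$\GL_2(\Z)$ and that $0$ is its only fixed point in $\T^2$.
\end{proof}

\section{Classification of the II\texorpdfstring{$_1$}{1} factors}

We use the following theorem of Popa and Vaes \cite[Theorem~1.1]{PV14}.

\begin{theorem}[Popa--Vaes]\label{thm.PV}
Let $\Gamma$ be a countable, nonamenable, weakly amenable group in class
$\mathcal S$, and let $\Gamma\acts X$ be an essentially free, ergodic, probability
measure preserving action. Then every Cartan subalgebra of $L^\infty(X)\rtimes\Gamma$
is unitarily conjugate to $L^\infty(X)$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm.factors}]
The groups $\Gamma^{\mathsf T}$ and $\Lambda^{\mathsf T}$ are strongly irreducible
and proximal, as one sees by taking annihilators and comparing eigenvalues. The
Fourier transform identifies $M=L(\Z^d\rtimes\Gamma)$ with
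$L^\infty(\T^d)\rtimes\Gamma^{\mathsf T}$, and similarly for $\Lambda$. By
Lemma~\ref{lem.linear} and Theorem~\ref{thm.PV}, the factor $M$ has a unique Cartan
subalgebra up to unitary conjugacy.

Suppose that $M\cong L(\Z^{d'}\rtimes\Lambda)^t$. The amplification of
$L^\infty(\T^{d'})$ gives a Cartan subalgebra of $M$, which is then conjugate to
$L^\infty(\T^d)$. By \cite{FM77}, the relation $\cR(\Gamma^{\mathsf T})$ is isomorphic
to the amplification $\cR(\Lambda^{\mathsf T})^t$. Theorem~\ref{thm.main} gives $t=1$
and $d=d'$, and shows that $\Gamma^{\mathsf T}$ and $\Lambda^{\mathsf T}$ are
conjugate in $\GL_d(\Z)$. Hence so are $\Gamma$ and $\Lambda$. Conversely, conjugate
subgroups give isomorphic semidirect products.

By uniqueness of the Cartan subalgebra, every class in $\Out(M)$ has a representative
that preserves $L^\infty(\T^d)$. Put $\cR=\cR(\Gamma^{\mathsf T})$. By \cite{FM77},
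the automorphisms preserving $L^\infty(\T^d)$ form the group
$Z^1(\cR,\T)\rtimes\Aut(\cR)$, and the inner ones among them form the subgroup
$B^1(\cR,\T)\rtimes[\cR]$. So $\Out(M)\cong H^1(\cR,\T)\rtimes\Out(\cR)$, and
Corollary~\ref{cor.out} completes the proof.
\end{proof}

\end{document}
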